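\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\cA}{\mathcal A}\newcommand{\Ain}{\mathcal A_\infty}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}\newcommand{\bR}{\mathbb R}
\newcommand{\Om}{\Omega}\newcommand{\ve}{\varepsilon}
\newcommand{\Tmn}{T_{\mu\nu}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\dom}{\operatorname{dom}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\begin{center}
{\Large\bf The Averaged Null Energy Condition\\[6pt]
for General Quantum Field Theories\\[6pt]
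in Three, Four and Five Dimensions}\\[16pt]
Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} We prove the averaged null energy
condition for local quantum field theories on Minkowski spacetime of
dimension three, four or five. It holds along every lightlike line, with
an absolutely convergent integral, in every smooth local excitation of
the vacuum. Besides standard hypotheses on the observables and on the
energy-momentum tensor, we use only a growth bound on the vacuum
two-point function of that tensor, which canonical scaling satisfies. No
mass gap, scale invariance or operator product expansion is assumed. The
proof identifies null plane integrals of the energy-momentum tensor with
generators of half-sided modular translations. An example shows that in
more than two dimensions the condition can fail if the growth bound is
dropped.}

\section{Introduction}

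A state $\psi$ of a quantum field theory on Minkowski spacetime obeys the
averaged null energy condition (ANEC) if
\begin{equation}\label{anec}
\int_{-\infty}^{\infty}\la\psi,\Tmn[sk+x]\psi\ra\,k^\mu k^\nu\,ds\ \ge\ 0
\end{equation}
for all lightlike $k$ and all points $x$. Conditions of this type can
replace the pointwise energy conditions, which quantum fields violate, in
singularity theorems and in topological censorship \cite{Borde,FSW}. In
conformal field theory they constrain three-point functions \cite{HM}.

The first proofs of ANEC concerned free fields \cite{Kli,WY,Fol}. Verch
\cite{Ver} then derived it from general principles for two-dimensional
theories with a mass gap. There the integral \eqref{anec} is the total
null momentum, so that the spectrum condition applies. He left the case
of higher dimensions open. In that case a single light ray carries only a
part of the momentum, and the spectrum condition does not determine the
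sign of this part.

Since then ANEC has been established in higher dimensions by the methods
of theoretical physics. Faulkner, Leigh, Parrikar and Wang \cite{FLPW}
combine the monotonicity of modular Hamiltonians with a perturbative
computation of their dependence on the shape of a half-space. Hartman,
Kundu and Tajdini \cite{HKT} use the lightcone operator product expansion
at an interacting ultraviolet fixed point. Conformal theories are also
treated in \cite{KS}. Casini, Test\'e and Torroba \cite{CTT}, extending
Wall's formula for free fields \cite{Wall}, argue that the modular
Hamiltonian of a cut of a null plane is an integral of $\Tmn$, and relate
this to half-sided modular inclusions. A rigorous counterpart for the
free scalar field is given in \cite{MTW}. The rigorous work on the quantum
null and dominant energy conditions \cite{CF,HL,Fau,HLM} is phrased in
terms of the positive generator of a half-sided modular inclusion, whose
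identification with an integral of $\Tmn$ remains formal there. Null cuts
and light-ray integrals also occur in the lecture notes \cite{Nak} on a
recent preprint about scale and conformal symmetry in four dimensions. We
have seen only excerpts of these notes, and not the preprint, so there
may be an overlap with the scale invariant four-dimensional case of our
result.

Here we prove that identification, for convex polyhedral cuts, in general
theories of dimension $d=3,4,5$, and deduce ANEC. To our knowledge it is
the first mathematically complete derivation of ANEC in more than two
dimensions that needs neither free field equations nor scale invariance.
The hypotheses are those of \cite{Ver}, strengthened by Poincar\'e
covariance, the Reeh--Schlieder property and the Bisognano--Wichmann
property, and with the mass gap replaced by a bound on the two-point
function of $\Tmn$. In terms of the short distance scaling dimension of
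$\Tmn$, whose canonical value is $d$, the bound admits all values up to
$(d+5)/2$. We do not treat $d\ge6$.

That ANEC should follow from the monotonicity of modular operators is the
idea of \cite{FLPW}, and the use of half-sided modular inclusions is
taken from \cite{CTT}. Our contribution is a way of identifying the
generator $P_\sigma$ that belongs to a cut $\sigma$. It satisfies
$P_\sigma=i[K,P_\sigma]$, where $K$ generates boosts, and $K$ is an
integral of $\Tmn$ which can be pushed onto the null plane. Where the cut
is flat, we show that $P_\sigma$ acts on $\Tmn$ as a Poincar\'e
generator. The edges of the cut do not contribute, because they have
capacity zero in the Sobolev space $H^{1/2}$. Commutators of this kind
are studied formally in \cite{CTT,CS}.

Section 2.1 lists the assumptions, Section 2.2 draws the consequences
that we need, and Section 2.3 contains the theorem and its proof. Section
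3 shows that the theorem of \cite{Ver} does not extend to $d\ge3$ without
some further hypothesis. Section 4 says what remains open.

\section{ANEC in quantum field theory on Minkowski spacetime of dimension
three to five}

\subsection{Assumptions}

{\it Notation.} Let $d\in\{3,4,5\}$. We write $x=(u,v,y)$ with
$u=(x^0+x^1)/\sqrt2$, $v=(x^0-x^1)/\sqrt2$ and $y\in\bR^{d-2}$, so that
$x^2=2uv-|y|^2$. Tensor indices $u,v,i$ refer to these coordinates. The
right wedge is $W=\{u>0,\ v<0\}$. For a double cone $\cO$, let $\cC(\cO)$
be the union of the causal future and the causal past of
$\overline\cO$. Scalar products are antilinear in the first entry. The
sign $\lesssim$ means $\le$ up to a constant.

We consider data $\{\cH,\cA,U,\Om,\Tmn\}$ with the following properties.

\begin{itemize}
\item[(i)] $\cO\mapsto\cA(\cO)$ is an isotonous and local net of von
Neumann algebras on $\cH$, indexed by double cones. For a wedge, the
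algebra is the one generated by the double cones whose closures lie in
it. We put $\cM=\cA(W)$.

\item[(ii)] The net is covariant under a strongly continuous unitary
representation $U$ of the proper orthochronous Poincar\'e group. The flow
of a Killing field $\xi$ is implemented by $e^{itG_\xi}$. We write $H$,
$P_u$, $P_v$, $K$ for the generators that belong to $\partial_0$,
$\partial_u$, $\partial_v$, $u\partial_u-v\partial_v$.

\item[(iii)] The spectrum condition holds. The unit vector $\Om$ is
invariant under $U$ and cyclic for every $\cA(\cO)$.

\item[(iv)] The modular operator of $(\cM,\Om)$ is $e^{-2\pi K}$
(Bisognano--Wichmann property). The modular conjugation is denoted by $J$.

\item[(v)] Let $\Ain(\cO)$ consist of those $A\in\cA(\cO)$ for which
$g\mapsto U(g)AU(g)^*$ is smooth in norm, and let
$\Ain=\bigcup_\cO\Ain(\cO)$. The energy-momentum tensor $\Tmn=T_{\nu\mu}$
is a hermitian, Poincar\'e covariant operator valued distribution on the
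invariant domain $D=\bigcap_n\dom H^n$. If $\supp f$ is spacelike to
$\cO$, then $\Tmn(f)$ commutes on $D$ with $\Ain(\cO)$.

\item[(vi)] $\partial^\mu\Tmn=0$.

\item[(vii)] $\Tmn$ generates the Poincar\'e transformations. Precisely,
let $\xi$ be a Killing field and $A\in\Ain(\cO)$. Let $\omega$ be a
compactly supported one-form which near $\cC(\cO)$ equals $dh$, where $h$
is smooth, $h=1$ in the far future part of $\cC(\cO)$ and $h=0$ in its far
past part. Then
$$[T(\xi,\omega),A]\Om=G_\xi A\Om,\qquad
T(\xi,\omega):=\int\Tmn\,\xi^\mu\omega^\nu\,d^dx .$$

\item[(viii)] There are an integer $m\ge1$ and a constant $c$ with
$$\|(1+H)^{-m}\Tmn(f)(1+H)^{-m}\|\le c\,\|f\|_{L^1}.$$

\item[(ix)] There is a measure $\rho$ on $[0,\infty)$ such that, with
$p_0=(|\vec p\,|^2+s)^{1/2}$,
\begin{equation}\label{KL}
\|\Tmn(f)\Om\|^2\le\int d\rho(s)\int\frac{d^{d-1}p}{2p_0}\,
p_0^4\,|\hat f(p)|^2
\end{equation}
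and
\begin{equation}\label{growth}
\rho([0,s])\lesssim s^{(d-2)/2}+s^{3/2}\qquad(s\ge0).
\end{equation}
\end{itemize}

The states we deal with are the smooth local excitations of the vacuum,
$$\cV=\{A\Om:\ A\in\textstyle\bigcup_\cO\cA(\cO),\ A\Om\text{ is a
$C^\infty$ vector for }U\}.$$
This space contains $\Ain\Om$. It is dense and Poincar\'e invariant. We
denote by $\|\psi\|_n$ the sum of the norms of the monomials of degree
$\le n$ in the Poincar\'e generators, applied to $\psi$.

\subsection{Comments and some implications}

Property (iv) is a theorem for nets generated by Wightman fields
\cite{BW}. By (v) and (vi), it suffices to require (vii) for one choice of
$h$, for instance a smoothed step function of $x^0$. This is the usual
form of the condition. We shall use it only for boosts. Condition (viii)
is the energy bound of \cite{Ver}.

Inequality \eqref{KL} is the K\"all\'en--Lehmann representation of a
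conserved symmetric tensor. Up to a constant, $\rho$ is the sum of the
spin two and spin zero spectral measures, when the tensor structures are
written as quartic polynomials in $p$. Thus the real assumption is
\eqref{growth}. If $\Tmn$ scales with dimension $\Delta_T$, then
$\rho([0,s])\propto s^{\Delta_T-1-d/2}$, and the canonical value
$\Delta_T=d$ gives $s^{(d-2)/2}$. So \eqref{growth} requires
$\Delta_T\le(d+5)/2$ at short distances. At long distances it requires
decay at least at the canonical rate, which is automatic if there is a
mass gap. For $d=4$ it leaves room for logarithmic and small power
corrections to canonical scaling at short distances.

For $\kappa\ge1$ we have on $D$
\begin{equation}\label{comm}
(\kappa+H)^n\,\Tmn(f)=\sum_{l=0}^n\binom nl\Tmn\big((i\partial_0)^lf\big)
(\kappa+H)^{n-l}.
\end{equation}
With (viii), this gives
$\|\Tmn(f)(1+H)^{-2m}\|\lesssim\max_{l\le m}\|\partial_0^lf\|_{L^1}$. Also,
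as in \cite[Prop.~2.3]{Ver}, the pointlike field $\Tmn[x]$ exists as a
form on $D$. Its matrix elements are smooth, and each of their
derivatives is bounded uniformly in $x$.

We use four standard facts from modular theory; see \cite{BR,Bor00}. If
$\Om$ is cyclic and separating for $\cN$, we write its modular operator
as $e^{-2\pi K_\cN}$.

\begin{itemize}
\item[(M1)] By (iv) and Takesaki's theorem, the commutant of a wedge
algebra is the algebra of the opposite wedge. Hence, by (v), the closure
of $\Tmn(f)$ is affiliated with the algebra of each wedge containing
$\supp f$.

\item[(M2)] Let $A\in\cM$ and
$e^{\pi\kappa}\varphi(\kappa)=\int G(t)e^{it\kappa}dt$ with $G\in L^1$.
Since $JA^*J\Om=e^{-\pi K}A\Om$,
$$\varphi(K)A\Om=B\Om,\qquad
B=\int G(t)\,e^{itK}JA^*Je^{-itK}dt\in\cM'.$$
The same holds for any other wedge.

\item[(M3)] If $\cN_1\subset\cN_2$, then $K_{\cN_1}\le K_{\cN_2}$ as forms
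on the intersection of the two operator domains.

\item[(M4)] \cite{Bor92,Wie,AZ} Let $\Om$ be cyclic for $\cN\subset\cM$,
and let $e^{itK}\cN e^{-itK}\subset\cN$ for $t\ge0$. Then there is a
selfadjoint $P\ge0$ with $P\Om=0$, $\cN=e^{iP}\cM e^{-iP}$,
$e^{itK}Pe^{-itK}=e^tP$ and $JPJ=P$. Moreover $JP_uJ=P_u$ and $JP_vJ=P_v$.
\end{itemize}

Our first statement ensures that the integral \eqref{anec} exists. It
does not use (ix).

\begin{Prop}\label{decay}
There are $n,C$ with the following property. If $\psi_j=A_j\Om\in\cV$,
$j=1,2$, with $A_j$ localized in $\{|u|,|v|,|y|<a\}$, $a\ge1$, then
$$|\la\psi_1,T_{uu}[u,0,0]\psi_2\ra|\le C\,a^n(1+|u|)^{-3/2}
\prod_{j=1,2}\big(\|A_j\|+\|\psi_j\|_n\big).$$
By covariance, the same bound holds on each parallel line, with a
constant that grows polynomially in its distance from the origin.
\end{Prop}

\begin{proof}
Only large $|u|$ matters. We take $u=r>0$; for negative $u$ one uses a
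left wedge in the same way. In this proof the constants may contain the
factor $a^n\prod(\|A_j\|+\|\psi_j\|_n)$. Put $V=r^{-iK}$, $x_0=(1,0,0)$ and
$F(x)=\la V\psi_1,T_{uu}[x]V\psi_2\ra$. We must show that
$|F(x_0)|\lesssim r^{1/2}$. Near $x_0$,
$$F(u,v,y)=r^2u^{-2}\la u^{-iK}\psi_1,T_{uu}[r,uv/r,y]\,u^{-iK}\psi_2\ra,$$
so each derivative of $F$ is $O(r^2)$ there.

Let $\lambda=r^{-1/(28m)}$, and let $n'$ be a large integer depending only
on $m$. Choose a real, compactly supported Gevrey function $f$, with
$\|\partial_0^lf\|_{L^1}\le C(Cl^2)^l$, whose integral is $1$ and whose
moments of orders $1,\dots,n'-1$ vanish. Let $X$ be $T_{uu}$ smeared with
$\lambda^{-d}f((x-x_0)/\lambda)$. Then
$F(x_0)=\la V\psi_1,XV\psi_2\ra+O(r^2\lambda^{n'})$, and the error is
$O(1)$.

The operator $A_2$ is localized in the wedge $W_*=\{u>-a,\ v<a\}$, with
boost generator $K_*$. Let $g$ be a finite linear combination of centred
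Gaussians with the same moment conditions as $f$. By (M2) there is
$B\in\cA(W_*)'$ with
$$B\Om=\int g(t)e^{i\lambda tK_*}\psi_2\,dt,\qquad
\|B\|\le Ce^{C/\lambda^2}\|A_2\|.$$
Taylor's formula gives $\|(1+H)^{2m}(\psi_2-B\Om)\|\lesssim\lambda^{n'}$.
Hence $\|XV(\psi_2-B\Om)\|\lesssim\lambda^{n'-m}r^{2m}\lesssim1$.

By (M1), $VBV^*$ commutes with the closure of $X$. Since $X$ is
symmetric, $\|X^j\phi\|$ is log-convex in $j$ for $\phi\in D$. Therefore
$$\|XVB\Om\|\le\big(\|B\|\,\|X^j\Om\|\big)^{1/j}\|B\Om\|^{1-1/j}.$$
Take $\kappa=C'j^3/\lambda$ with $C'$ large. Then \eqref{comm}, (viii) and
the Gevrey bound give
$\|(\kappa+H)^lX\phi\|\le C\|(\kappa+H)^{l+2m}\phi\|$ for all
$l\le2m(j-1)$, with $C$ independent of $j$. So
$\|X^j\Om\|^{1/j}\le C\kappa^{2m}$. For $j=\lceil\lambda^{-2}\rceil$ we get
$\|XVB\Om\|\lesssim\lambda^{-14m}=r^{1/2}$.
\end{proof}

The next lemma controls the modular generator of a subalgebra, however
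small, in terms of that of a wedge. The use of the natural cone in part
(b) is suggested by \cite{CF}.

\begin{Lemma}\label{purif}
Let $\cM_*$ be a wedge algebra with boost generator $K_*$, and let $\Om$
be cyclic for $\cN\subset\cM_*$. Let $A\in\cM_*$, $\psi=A\Om\in\dom K_*$
and $c(A)=\|A\|+\|K_*\psi\|$. With an absolute constant $C$:
\begin{itemize}
\item[\rm(a)] If $A\in\cN$, then $\psi\in\dom K_\cN$ and
$\|K_\cN\psi\|\le C\,c(A)$.
\item[\rm(b)] If $X$ is closed, symmetric and affiliated with $\cN$, and
$\psi\in\dom X\cap\dom K_\cN$, then
$|\im\la K_\cN\psi,X\psi\ra|\le C\,c(A)\,\|X\psi\|$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\varphi$ be smooth, with values in $[0,1]$, equal to $1$ on
$(-\infty,0]$ and to $0$ on $[1,\infty)$. For $t\ge0$, (M2) provides
$B\in\cM_*'\subset\cN'$ with $B\Om=\varphi(K_*-t/2)\psi$ and
$\|B\|\le Ce^{\pi t/2}\|A\|$. If $Z\in\cN'$ is a contraction, then
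$\|e^{\pi K_\cN}ZB\Om\|=\|(ZB)^*\Om\|\le\|B\|$. Hence
$$\|1(K_\cN>t)Z\psi\|\le Ce^{-\pi t/2}\|A\|+\|1(K_*>t/2)\psi\|.$$
Squaring and integrating against $2t\,dt$ gives
\begin{equation}\label{tail}
\|1(K_\cN>0)K_\cN Z\psi\|\le C\,c(A).
\end{equation}
For (a), take $Z=1$ and note that $\|e^{-\pi K_\cN}\psi\|=\|A^*\Om\|$.

For (b), let $\zeta$ be the vector in the natural cone of $(\cN,\Om)$ that
induces the same functional on $\cN$ as $\psi$ \cite[Sect.~2.5.4]{BR}.
Then $\zeta=Z\psi$ for a partial isometry $Z\in\cN'$. The modular
conjugation of $\cN$ fixes $\zeta$ and reverses the sign of $K_\cN$. So
\eqref{tail} yields $\|K_\cN\zeta\|\le C\,c(A)$. For $Y\in\cN$, the vectors
$\psi$ and $\zeta$ give the same expectation value to
$e^{itK_\cN}Ye^{-itK_\cN}\in\cN$. Differentiating at $t=0$, we find
\begin{align*}
|\la K_\cN\psi,Y\psi\ra-\la Y^*\psi,K_\cN\psi\ra|
&=|\la K_\cN\zeta,Y\zeta\ra-\la Y^*\zeta,K_\cN\zeta\ra|\\
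&\le\|K_\cN\zeta\|\,(\|Y\psi\|+\|Y^*\psi\|).
\end{align*}
Now take $Y=X\,1(|X|\le n)$. Both $Y\psi$ and $Y^*\psi$ tend to $X\psi$ as
$n\to\infty$.
\end{proof}

We turn to cuts of the null plane $v=0$. For an affine function $\ell$ on
$\bR^{d-2}$, let $P_\ell$ be the generator of the Killing field
$$\xi_\ell=\ell(y)\,\partial_u+v\,\nabla\ell\cdot\partial_y .$$
These fields commute with each other, and
$e^{itK}P_\ell e^{-itK}=e^tP_\ell$. The flow of $\xi_\ell$ at time $1$
carries $W$ to the wedge
\begin{equation}\label{Wl}
\begin{split}
W_\ell&=\{v<0,\ u>\ell(y)+\tfrac12|v|\,|\nabla\ell|^2\}\\
&=\Big\{v<0,\ u+\frac{|y-y'|^2}{2|v|}>\ell(y')\text{ for all }y'\Big\}.
\end{split}
\end{equation}
By a {\it cut} we mean the maximum $\sigma$ of finitely many affine
functions. We put
$$\cM_\sigma=\bigcap_{\ell\le\sigma}\cA(W_\ell),\qquad
K_\sigma=K_{\cM_\sigma},$$
where $\ell$ runs through all affine minorants of $\sigma$. By \eqref{Wl},
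$\cM_\sigma$ contains the algebra of a double cone, so $\Om$ is cyclic for
it. The algebra decreases as $\sigma$ increases. Conjugation by $e^{itK}$
maps it to $\cM_{e^t\sigma}$, and conjugation by $e^{iP_\ell}$ maps it to
$\cM_{\sigma+\ell}$.

If $\sigma\ge0$, then (M4) applies to $\cM_\sigma\subset\cM$ and gives a
generator $P_\sigma\ge0$. For $s>0$ we have
$\cM_{s\sigma}=e^{isP_\sigma}\cM e^{-isP_\sigma}$, and so
\begin{equation}\label{group}
e^{itK_{s\sigma}}=e^{is(1-e^t)P_\sigma}e^{itK}.
\end{equation}
Thus a vector in $\dom K$ lies in $\dom K_{s\sigma}$ if and only if it
lies in $\dom P_\sigma$, and then $K_{s\sigma}=K-sP_\sigma$ on it. We shall
not need to know whether $P_\sigma$ is additive in $\sigma$. Define
$$\cQ=\{A\Om: A\in\Ain(\cO),\ \overline\cO\subset W\},\qquad
|\phi|_\pm=\|(1+P_v)^{\pm1/2}\phi\|.$$

\begin{Lemma}\label{cuts}
Let $\sigma,\tau\ge0$ be cuts.
\begin{itemize}
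\item[\rm(a)] If $\sigma=\tau+\ell$ with $\ell$ affine, then $P_\tau$ and
$P_\ell$ commute strongly and $e^{iaP_\sigma}=e^{iaP_\tau}e^{iaP_\ell}$. In
particular, $P_\tau$ commutes with $P_u$.
\item[\rm(b)] $\cQ\subset\dom P_\sigma$. If $\sigma\ge\tau$, then
$P_\sigma\ge P_\tau$ on $\cQ$.
\item[\rm(c)] $\cQ$ is a core for $P_v+cP_u$, $c\ge0$, and for $P_u$.
\item[\rm(d)] $|P_\sigma\phi|_+<\infty$ for all $\phi\in\cQ$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) We have $\cM_{s\sigma}=e^{isP_\ell}\cM_{s\tau}e^{-isP_\ell}$. Inserting
\eqref{group} on both sides, with $a=s(1-e^t)$, we get
$$e^{iaP_\sigma}=e^{isP_\ell}e^{iaP_\tau}e^{i(a-s)P_\ell}
\qquad(a<0<s).$$
The right side is therefore independent of $s$, and the claim follows.
For the last statement take $\ell=1$.

(b) If $\overline\cO\subset W$, then $\cA(\cO)\subset\cM_{s\sigma}$ for
small $s>0$, by \eqref{Wl}. Lemma~\ref{purif}(a) and \eqref{group} give
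\begin{equation}\label{Pbound}
\|P_\sigma A\Om\|\le C_\cO\,(\|A\|+\|KA\Om\|),\qquad A\in\Ain(\cO).
\end{equation}
The inequality $P_\sigma\ge P_\tau$ is (M3).

(c) Let $S$ be one of these operators, and suppose that
$\phi\perp(1+S)\cQ$. For $A\in\Ain(\cO)$, $\overline\cO\subset W$, the
function $x\mapsto\la\phi,(1+S)U(x)A\Om\ra$ vanishes near $0$. By the
spectrum condition it vanishes everywhere. The vectors $U(x)A\Om$ span a
dense, translation invariant subspace of $\dom S$, which is a core. So
$\phi=0$.

(d) Let $L$ be a Lipschitz constant of $\sigma$, and put
$S=P_v+\frac12L^2P_u$ and $V_\ve=e^{i\ve P_v}$. For $\ve>0$, translation by
$-\ve$ in $v$ maps $W_\ell$ into $W_{\ell-\ve|\nabla\ell|^2/2}$. Hence
$V_\ve^*\cM_\sigma V_\ve\subset\cM_{\sigma-\ve L^2/2}$. Let $\phi\in\cQ$ or
$\phi\in J\cQ$, and let $\ve$ be small. Then (M3) gives
$$\la\phi,(K-\ve P_v)\phi\ra-\la V_\ve\phi,P_\sigma V_\ve\phi\ra
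\le\la\phi,(K+\tfrac12\ve L^2P_u-P_\sigma)\phi\ra .$$
For $\phi\in\cQ$, let $f(\ve)=\la V_\ve\phi,P_\sigma V_\ve\phi\ra$. The last
inequality, applied to $\phi$ and to $J\phi$, reads
$f(0)-f(\pm\ve)\le\ve\la\phi,S\phi\ra$. By \eqref{Pbound}, $f$ is
differentiable at $0$, so $|f'(0)|\le\la\phi,S\phi\ra$. Since $P_u$
commutes with $P_\sigma$, this means
$$|\la S\phi,P_\sigma\phi\ra-\la P_\sigma\phi,S\phi\ra|\le\la\phi,S\phi\ra .$$
By polarization, and since $S\phi\in\cQ$, we obtain for all
$\phi'\in\cQ$
$$|\la S\phi',P_\sigma\phi\ra|\le\|\phi'\|\,\|P_\sigma S\phi\|
+\|S^{1/2}\phi'\|\,\|S^{1/2}\phi\|.$$
By (c) this extends to $\phi'\in\dom S$. Therefore
$P_\sigma\phi\in\dom S^{1/2}\subset\dom P_v^{1/2}$.
\end{proof}

Finally we estimate the vacuum fluctuations of the boost current
$j_\mu=uT_{\mu u}-vT_{\mu v}$. This is the only place where (ix) enters.
Fix smooth functions $\chi,\vartheta,\theta:\bR\to[0,1]$ with
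\begin{gather*}
\chi=1\text{ on }[-1,1],\qquad\supp\chi\subset[-2,2],\\
\vartheta=0\text{ on }(-\infty,-2],\quad\vartheta=1\text{ on }[-1,\infty),\\
\theta=0\text{ on }(-\infty,\tfrac14],\quad
\theta=1\text{ on }[\tfrac12,\infty).
\end{gather*}
For $0<\ve\le\frac14$ and $r\ge\Lambda\ge1$ put
$\vartheta_\ve(v)=\vartheta(v/\ve)$, $\chi_r(u)=\chi(u/r)$ and
$b(v)=(\vartheta_\ve(v)-1)\vartheta(v/3)$. For real test functions $a(u)$
and $\gamma(y)$ define
\begin{align*}
X(a,\gamma)&=\int a(u)\,\vartheta_\ve'(v)\,\gamma(y)\,j_u\,d^dx,\\
Y(\gamma)&=\int\theta(u)\chi_r'(u)\,b(v)\,\gamma(y)\,j_v\,d^dx,\\
Z_\Lambda(\gamma)&=-\sum_i\int\theta(u/\Lambda)\chi_r(u)\,b(v)\,
\partial_i\gamma(y)\,j_i\,d^dx .
\end{align*}
So $X$ is the flux through a piece of the null plane, thickened by $\ve$
towards $v<0$. The operators $Y$ and $Z_\Lambda$ are fluxes through a cap
and a side wall, and both are localized in $W$. Given $y_0$, let
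$\gamma_R(y)=\chi(|y-y_0|/R)$.

\begin{Lemma}\label{vac}
The following bounds hold uniformly in $\ve$ and $r$ with $\ve r\le1$.
\begin{itemize}
\item[\rm(a)] If $a(u)=a_0(u/r')$ with $0<r'\le r$ and $a_0$ fixed, then
$\|X(a,\gamma)\Om\|\le C_\gamma(\ve r')^{-3/4}$.
\item[\rm(b)] $|X(\chi_r,\gamma)\Om|_-+|Y(\gamma)\Om|_-\le
C_\gamma\big(r^{-1/4}+(\ve r^3)^{-1/4}\big)$.
\item[\rm(c)] $|Z_1(\gamma)\Om|_-\le C\,\|\gamma\|_{H^{1/2}(\bR^{d-2})}$.
\item[\rm(d)] $|(1+R^2P_u)Z_{R^2/4}(\gamma_R)\Om|_-\le C$ for
$2\le R\le r^{1/2}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $q$ be the transverse momentum and $w=p_up_v=(s+|q|^2)/2$. The
invariant measure on a mass shell is $dq\,dp_u/(2p_u)$. Inequality
\eqref{KL} bounds the spectral measure of each component of $\Tmn$, in
every frame obtained by a boost $e^{itK}$. Near a given $p$ we use the
frame in which $p_u$ and $p_v$ are comparable. For Borel functions $F$
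this gives
\begin{equation}\label{weights}
\|F(P)T_{\alpha\beta}(f)\Om\|^2\lesssim\int d\rho(s)\,dq\,
\frac{dp_u}{p_u}\,|F(p)|^2\,\big|\pi_\alpha\pi_\beta\hat f(p)\big|^2,
\end{equation}
where $\pi_u=p_u$, $\pi_v=p_v$ and $\pi_i=w^{1/2}$. We call
$|\pi_\alpha\pi_\beta\hat f|$ the amplitude. Below, $N$ is arbitrarily
large. We shall use the elementary bound
\begin{equation}\label{elem}
\int_0^\infty\frac{dz}z\,
\frac{\big(z+\min(1,t/z)\big)^2}{(1+z)^{4}(1+t/z)}\lesssim\frac1{1+t}
\qquad(t>0).
\end{equation}

(a) With $z=r'p_u$, both terms of $X(a,\gamma)$ have amplitude
$$\lesssim|\hat\gamma(q)|\,z\,(1+z)^{-N}(1+\ve p_v)^{-N}.$$
Since $(1+z)(1+\ve p_v)\ge1+\ve r'w$, the squared norm is
$\lesssim\int d\rho(s)(1+\ve r's)^{-2}\lesssim(\ve r')^{-3/2}$.

(b) Looking at $b'$ and $(vb)''$, one finds
$$|\hat b(p_v)|\lesssim(1+p_v)^{-1}(1+\ve p_v)^{-N},\qquad
|\widehat{vb}(p_v)|\lesssim(1+p_v)^{-2}(1+\ve p_v)^{-N}.$$
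With $z=rp_u$, all amplitudes in $X(\chi_r,\gamma)$ and $Y(\gamma)$ are
therefore
$$\lesssim|\hat\gamma(q)|\,\big(z+\min(1,p_v)\big)(1+z)^{-N}
(1+\ve p_v)^{-N}.$$
By \eqref{elem} with $t=rw$, the squared $|\cdot|_-$ norms are
$\lesssim\int d\rho(s)\,(1+rs)^{-1}(1+\ve rs)^{-2}$. By \eqref{growth}, the
range $s\le1$ contributes $O(r^{-1/2})$ and the range $s>1$ contributes
$O(r^{-1}(\ve r)^{-1/2})$.

(c), (d) Let $a(u)=\theta(u/\Lambda)\chi_r(u)$ and $z=\Lambda p_u$. Looking
at $a'$ and $(ua)''$, one finds $|\hat a|\lesssim p_u^{-1}(1+z)^{-N}$ and
$|\widehat{ua}|\lesssim p_u^{-2}(1+z)^{-N}$, uniformly in $r\ge\Lambda$. So
the terms of $Z_\Lambda(\gamma)$ have amplitude
$$\lesssim|q|\,|\hat\gamma(q)|\,w^{-1/2}\min(1,p_v)\,(1+z)^{-N}.$$
We use \eqref{elem} with $t=\Lambda w$, and the inequality
$|q|^2/(s+|q|^2)\le(1+\Lambda|q|^2)/(1+\Lambda|q|^2+\Lambda s)$. This gives
$$|(1+\Lambda P_u)Z_\Lambda(\gamma)\Om|_-^2\lesssim
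\int dq\,|\hat\gamma(q)|^2(1+\Lambda|q|^2)
\int\frac{d\rho(s)}{(1+\Lambda|q|^2+\Lambda s)^2}.$$
For $\Lambda=1$ the inner integral is $\lesssim(1+|q|^2)^{-1/2}$, which
proves (c). For $\Lambda=R^2/4$ it is $\lesssim R^{2-d}$, while
$\int|\hat\gamma_R|^2(1+\Lambda|q|^2)\,dq\lesssim R^{d-2}$. This proves (d).
\end{proof}

\subsection{Main result}

Let $\sigma_1,\sigma_2\ge0$ be cuts whose difference has compact support,
and let $c=\sup|\sigma_1-\sigma_2|$. By Lemma~\ref{cuts}(a,b),
$\pm(P_{\sigma_1}-P_{\sigma_2})\le cP_u$ on $\cQ$. By Lemma~\ref{cuts}(c),
the form $P_{\sigma_1}-P_{\sigma_2}$ therefore has a unique continuous
extension $Q_{\sigma_1,\sigma_2}$ from $\cQ$ to $\dom P_u^{1/2}$. It is
non-negative if $\sigma_1\ge\sigma_2$.

\begin{Thm}\label{main}
Let $\{\cH,\cA,U,\Om,\Tmn\}$ satisfy {\rm(i)--(ix)} in dimension $d=3$, $4$
or $5$. Let $\sigma_1,\sigma_2\ge0$ be cuts whose difference has compact
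support. Then, for all $\psi',\psi\in\cV$,
\begin{equation}\label{identity}
\int(\sigma_1-\sigma_2)(y)\,\la\psi',T_{uu}[u,0,y]\psi\ra\,du\,d^{d-2}y
=Q_{\sigma_1,\sigma_2}(\psi',\psi).
\end{equation}
\end{Thm}

\begin{Cor}[ANEC]\label{cor}
For every $\psi\in\cV$, every lightlike vector $k$ and every point $x$,
the integral \eqref{anec} converges absolutely and is non-negative. Its
value is the same for all energy-momentum tensors of the given net that
satisfy {\rm(v)--(ix)}.
\end{Cor}

\begin{proof}[Proof of the corollary]
By Poincar\'e covariance it suffices to consider the $u$-axis. By
Proposition~\ref{decay}, the integral
$\int\la\psi,T_{uu}[u,0,y]\psi\ra\,du$ converges absolutely and is
continuous in $y$. Take $\sigma_2=\max_i|y^i|$ and
$\sigma_1=\max(\sigma_2,\delta)$. Then
$\sigma_1-\sigma_2=(\delta-\max_i|y^i|)_+$. The right side of
\eqref{identity} with $\psi'=\psi$ is non-negative and does not involve
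$\Tmn$. Divide by $\int(\sigma_1-\sigma_2)\,d^{d-2}y$ and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of the theorem]
Write $\sigma_1$ and $\sigma_2$ as maxima of affine functions. Let
$\Sigma\subset\bR^{d-2}$ be the union of the finitely many hyperplanes on
which two different ones of these functions agree. Both cuts are affine on
each component of the complement of $\Sigma$. Call a double cone $\cO$
{\it admissible} if, for some $\delta>0$ and $y_0$,
$$\overline\cO\subset\{\delta<u<2\delta,\ -2\delta<v<-\delta,\
|y-y_0|<\delta\}$$
and the ball $|y-y_0|\le7\delta$ does not meet $\Sigma$. The complement of
$\Sigma$ contains arbitrarily large balls, so every double cone has an
admissible translate.

Fix an admissible $\cO$ and choose the unit of length so that $\delta=1$.
Let $A_0\in\Ain(\cO)$ and $A_t=e^{itK}A_0e^{-itK}$. With a normalized
centred Gaussian $g$, put
$$A=\int g(t)A_t\,dt\in\cM,\qquad\psi=A\Om .$$
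By (M2), with $G(t)=g(t+i\pi)$, there is $B\in\cM'$ such that
$$\psi=B\Om,\qquad B^*\Om=\int g(t-2\pi i)\,e^{itK}A_0^*\Om\,dt .$$
Let $\sigma$ be $\sigma_1$ or $\sigma_2$. We have
$P_\sigma e^{itK}=e^{-t}e^{itK}P_\sigma$ and
$|e^{itK}\phi|_+\le e^{|t|/2}|\phi|_+$. So by Lemma~\ref{cuts}(d) the
vectors
$$\eta=P_\sigma\psi,\qquad\eta^\sharp=P_\sigma B^*\Om$$
exist and have finite norm $|\cdot|_+$. The operators $A_0$, $A$ and their
adjoints have bounded commutators with $P_v$. By interpolation they are
bounded for $|\cdot|_+$. Differentiating the identity
$\la\psi,e^{itK}\eta\ra=e^t\la\eta,e^{itK}\psi\ra$ at $t=0$ gives
\begin{equation}\label{start}
\la\psi,P_\sigma\psi\ra=2\im\la\eta,K\psi\ra .
\end{equation}
For bounded $\varphi$ of compact support we set
$$E(\varphi)=\int\varphi(y)\,\la\psi,T_{uu}[u,0,y]\psi\ra\,du\,d^{d-2}y .$$
This converges absolutely by Proposition~\ref{decay}, since the constants
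for $A_t$ grow at most exponentially in $|t|$. There are four steps. In
the first three we show that
\begin{equation}\label{goal}
\la\psi,P_\sigma\psi\ra=\lim_{R\to\infty}E(\sigma\gamma_R).
\end{equation}
Throughout, $X_r=X(\chi_r,\gamma)$ with the thickness $\ve=r^{-5/2}$.

\medskip\noindent{\it 1) The flat parts of the cut.} We claim that, if
$\supp\gamma$ does not meet $\Sigma$, then
\begin{equation}\label{step1}
\lim_{r\to\infty}2\im\la\eta,[X_r,A]\Om\ra=E(\sigma\gamma).
\end{equation}
By linearity we may assume that $\sigma$ equals one affine function $\ell$
near $\supp\gamma$. By convexity $\tau=\sigma-\ell\ge0$. Since $\tau$ is
Lipschitz and vanishes near $\supp\gamma$,
\begin{equation}\label{tau}
\tau(y')\le C_1|y-y'|^2\qquad(y\in\supp\gamma,\ y'\in\bR^{d-2}).
\end{equation}
By Lemma~\ref{cuts}(a), $\eta=P_\ell\psi+P_\tau\psi$, so
$$\la\eta,[X_r,A]\Om\ra=-\la A^*\eta,X_r\Om\ra
+\la P_\ell\psi,X_r\psi\ra+\la P_\tau\psi,X_r\psi\ra .$$
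The first term is $O(r^{-1/8})$ by Lemma~\ref{vac}(b).

For the second term,
$2\im\la P_\ell\psi,X_r\psi\ra=-\la\psi,i[P_\ell,X_r]\psi\ra$, and
$i[P_\ell,\Tmn]$ is the Lie derivative of $\Tmn$ along $\xi_\ell$. The
expectation values of $\Tmn$ and of its derivatives are bounded. On the
support of $X_r$ we have $|v|\le2\ve$ and $|u|\le2r$. We may therefore put
$v=0$ everywhere except in $\vartheta_\ve'$, at the cost of an error
$O(\ve r^2)=O(r^{-1/2})$. After an integration by parts in $u$, what
remains is
$$\int\ell(y)\gamma(y)\,\partial_u\big(u\chi_r(u)\big)\,
\la\psi,T_{uu}[u,0,y]\psi\ra\,du\,d^{d-2}y .$$
This tends to $E(\ell\gamma)=E(\sigma\gamma)$ by dominated convergence.

It remains to show that the imaginary part of the third term tends to
zero. Choose $r_0=2^{-n}r$ with $r^{-1/2}/8\le r_0\le r^{-1/2}/4$. Write
$\chi_r$ as the sum of $\chi_{r_0}$ and of the differences
$\chi_{r'}-\chi_{r'/2}$, $r'=2r_0,4r_0,\dots,r$. Split each difference into
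its parts in $u>0$ and in $u<0$. Let $X'$ be one of the resulting pieces
of $X_r$, and let $r'$ be its scale. Then
\begin{equation}\label{dom}
\|X'\psi\|\lesssim(\ve r')^{-3/4}.
\end{equation}
Indeed, if the piece lies in $u>0$, then it is localized in $W$, so
$X'\psi=BX'\Om$ and Lemma~\ref{vac}(a) applies. Otherwise it lies in
$\{u\le r^{-1/2}/2,\ v\ge-2\ve\}$ and commutes with $A_t$ for
$|t|\le\frac12\log r$. These $t$ contribute at most $\|A_0\|\,\|X'\Om\|$.
For the other $t$ we use the energy bound
$\|X'A_t\Om\|\lesssim r^Ce^{C|t|}$. As $g$ is Gaussian, their contribution
decays faster than any power of $r$.

Now put $a=3r'$, $s=1/(4C_1\ve)$ and $\cN=\cM_{s\tau-a}$. By \eqref{tau},
every point of the support of $X'$ satisfies
$$u+\frac{|y-y'|^2}{2|v|}\ge-2r'+\frac{|y-y'|^2}{4\ve}>s\tau(y')-a
\qquad\text{for all }y'.$$
By \eqref{Wl} and (M1), the closure of $X'$ is affiliated with $\cN$.
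Moreover $\cN$ is contained in the wedge algebra $\cM_{-a}$, which contains
$A$ and has the boost generator $K+aP_u$. By \eqref{group} and
Lemma~\ref{cuts}(a), $\psi\in\dom K_\cN$ and
$$sP_\tau\psi=(K+aP_u)\psi-K_\cN\psi .$$
Lemma~\ref{purif}(b) and \eqref{dom} now give
$$|\im\la P_\tau\psi,X'\psi\ra|\lesssim s^{-1}(1+a)\,\|X'\psi\|
\lesssim\ve\,(1+r')\,(\ve r')^{-3/4}.$$
The sum over all pieces is
$\lesssim\ve^{1/4}(r_0^{-3/4}+r^{1/4})\lesssim r^{-1/4}$. This proves
\eqref{step1}.

\medskip\noindent{\it 2) The boost as a flux through the null plane.} Let
$R\ge7$. Let $\gamma=\gamma_R-\beta$, where $\beta$ is a real test function
that vanishes for $|y-y_0|\le6$. We claim that
\begin{equation}\label{step2}
\limsup_{r\to\infty}|\la\eta,K\psi-[X_r,A]\Om\ra|
\le C\|\beta\|_{H^{1/2}}+\delta_R ,
\end{equation}
where $C$ is independent of $R$ and $\beta$, and $\delta_R$ is independent
of $\beta$ and tends to $0$ as $R\to\infty$.

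For the moment let $r\ge R^2$ and $\ve\le\frac14$ be unrelated. Put
$$\Gamma=\chi_r(u)\gamma(y),\qquad\Theta=\theta(u)\vartheta(v/3),\qquad
h=\Gamma\vartheta_\ve+(1-\Gamma)\Theta .$$
Near the causal future of $\overline\cO$ we have $\Theta=1$, and on that
set $h=1$ outside a compact part. Near the causal past we have
$\vartheta_\ve=0$. A point of the causal past that lies in $\supp\Theta$
has $\frac14\le u\le2$ and $-6\le v\le-1$. Hence it has
$|y-y_0|<1+\sqrt{35/2}<6$, and $\Gamma=1$ near it. It follows that $h=0$
near the causal past, and that
$$dh=\Gamma\,d\vartheta_\ve+\theta(u)\,b(v)\,d\Gamma
\qquad\text{near }\cC(\cO).$$
The right side has compact support. A point of $\cC(\cO)$ with
$u\ge\frac14$, $-6\le v\le0$ and $|y-y_0|\ge R$ lies in the causal future,
and so has $u\ge(R-1)^2/4>R^2/8$. In the term containing $d\gamma_R$ we may
therefore replace $\theta(u)$ by $\theta(4u/R^2)$. Thus (vii) gives
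\begin{equation}\label{gauss}
\begin{split}
KA_0\Om-[X(\chi_r,\gamma),A_0]\Om&=[Y',A_0]\Om,\\
Y'&=Y(\gamma)-Z_1(\beta)+Z_{R^2/4}(\gamma_R).
\end{split}
\end{equation}

The operator $Y'$ is symmetric and localized in $W$. For $s\ge0$ the
operator $B_s=e^{-isP_\sigma}Be^{isP_\sigma}$ belongs to $\cM'$, so that
$\la B_s\Om,Y'A_0\Om\ra=\la Y'\Om,A_0B_s^*\Om\ra$. The derivative at $s=0$
is $\la\eta,Y'A_0\Om\ra=-\la Y'\Om,A_0\eta^\sharp\ra$. The same argument
applies to $e^{-itK}Be^{itK}$. With $\eta_t=e^{-itK}\eta$ and
$\eta^\sharp_t=e^{-itK}\eta^\sharp$ it gives
\begin{equation}\label{pair}
\la\eta_t,[Y',A_0]\Om\ra=-\la Y'\Om,A_0\eta_t^\sharp\ra
-\la A_0^*\eta_t,Y'\Om\ra .
\end{equation}
The norms $|A_0\eta_t^\sharp|_+$ and $|A_0^*\eta_t|_+$ are $O(e^{|t|/2})$.

We return to $\ve=r^{-5/2}$ and write
$$\la\eta,K\psi-[X_r,A]\Om\ra=\int g(t)\,
\la\eta_t,KA_0\Om-[e^{-itK}X_re^{itK},A_0]\Om\ra\,dt .$$
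As in step 1, the range $|t|>\frac12\log r$ is negligible. The boosted
operator $e^{-itK}X_re^{itK}$ is $X_r$ with $(r,\ve)$ replaced by
$(re^{-t},\ve e^t)$. For $|t|\le\frac12\log r$ and large $r$ we may apply
\eqref{gauss}, \eqref{pair} and Lemma~\ref{vac} with these parameters.
After integration over $t$, the term $Y(\gamma)$ contributes
$O(r^{-1/8})$, and $Z_1(\beta)$ contributes at most
$C\|\beta\|_{H^{1/2}}$. By \eqref{weights}, $Z_{R^2/4}(\gamma_R)\Om$ is
orthogonal to $\ker P_u$. So by Lemma~\ref{vac}(d) its contribution is at
most
$$\delta_R=C\int g(t)\,\big(|\Pi_RA_0\eta_t^\sharp|_+
+|\Pi_RA_0^*\eta_t|_+\big)\,dt,\qquad
\Pi_R=\frac{1(P_u>0)}{1+R^2P_u}.$$
This tends to $0$ by dominated convergence, which proves \eqref{step2}.

\medskip\noindent{\it 3) The edges of the cut.} There are smooth functions
$e_n:\bR\to[0,1]$, equal to $1$ near $0$ and supported in $(-1/n,1/n)$,
with $\|e_n\|_{H^{1/2}(\bR)}\to0$. One can take the restrictions to a line
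of the usual logarithmic cutoffs in the plane, whose $H^1$ norms tend to
zero. Let $\lambda_j(y)=0$ be equations of the hyperplanes in $\Sigma$, and
put
$$\beta_n=\gamma_R\Big(1-\prod_j(1-e_n\circ\lambda_j)\Big).$$
We have $\|ff'\|_{H^{1/2}}\lesssim\|f\|_\infty\|f'\|_{H^{1/2}}
+\|f'\|_\infty\|f\|_{H^{1/2}}$, so $\|\beta_n\|_{H^{1/2}}\to0$ at fixed $R$.
For large $n$, $\beta_n$ vanishes for $|y-y_0|\le6$. The function
$\gamma_R-\beta_n$ vanishes near $\Sigma$. Both preceding steps therefore
apply to it, and with \eqref{start} they give
$$|\la\psi,P_\sigma\psi\ra-E(\sigma\gamma_R)+E(\sigma\beta_n)|
\le2C\|\beta_n\|_{H^{1/2}}+2\delta_R .$$
Let $n\to\infty$, so that $E(\sigma\beta_n)\to0$, and then let
$R\to\infty$. This proves \eqref{goal}. Subtracting the formulas for
$\sigma_1$ and $\sigma_2$, we obtain \eqref{identity} with $\psi'=\psi$.

\medskip\noindent{\it 4) General states.} Let the Gaussian $g$ tend to the
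delta function. The right side of \eqref{identity} converges because
$\psi\to A_0\Om$ in $\dom P_u$. The left side converges by
Proposition~\ref{decay} and dominated convergence. By polarization,
\eqref{identity} holds on $\Ain(\cO)\Om$ for every admissible $\cO$.

Next let $A',A\in\Ain$ be arbitrary. Consider the difference of the two
sides of \eqref{identity} for $\psi'=U(x')A'\Om$ and $\psi=U(x)A\Om$, as a
function of $(x',x)$. It vanishes on a non-empty open set, namely where
both translates are localized in a common admissible double cone. If the
$u$-integral is cut off, the spectrum condition shows that the Fourier
transform of this function is supported in a product of two closed light
cones. By Proposition~\ref{decay}, the cutoff can be removed with
polynomial bounds in $(x',x)$, so this support property persists. A
tempered distribution with such a Fourier transform that vanishes on an
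open set is zero \cite[Ch.~2]{SW}. Hence \eqref{identity} holds on
$\Ain\Om$.

Finally let $A\Om\in\cV$. Averaging $A$ over shrinking neighbourhoods of
the identity of the Poincar\'e group gives operators $A_n\in\Ain$ with
$\|A_n\|\le\|A\|$, localized in a fixed double cone. The vectors $A_n\Om$
converge to $A\Om$ in every norm $\|\cdot\|_l$. One more application of
Proposition~\ref{decay} extends \eqref{identity} to $\cV$.
\end{proof}

\section{A counterexample without the short distance bound}

In two dimensions, conservation, locality and the generation of the
symmetries suffice for ANEC in a massive theory \cite{Ver}. In higher
dimensions they do not, because they leave the transverse distribution of
the null momentum undetermined. The following elementary example shows
this. It may well be known, but we have no reference for it.

\begin{Prop}\label{counter}
Let $d\ge3$, and let $\Tmn$ be the canonical energy-momentum tensor of the
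free scalar field of positive mass. For $\lambda>0$ put
$\Tmn'=\Tmn+\lambda\Box\Tmn$. Then $\Tmn'$ satisfies {\rm(v)--(viii)}, and
it satisfies \eqref{KL} with a measure $\rho'$ that vanishes near $0$ and
has $\rho'([0,s])\lesssim s^{(d+2)/2}$. There is a vector $\psi\in\cV$ for
which the integral \eqref{anec}, formed with $\Tmn'$, is strictly negative
on some lightlike line.
\end{Prop}

\begin{proof}
Properties (v), (vi) and (viii) pass from $\Tmn$ to $\Tmn'$, with a larger
$m$. The measure $\rho$ of $\Tmn$ has a gap and grows like $s^{(d-2)/2}$,
and we may take $d\rho'=(1-\lambda s)^2d\rho$. For (vii), note that
$$(\Box T)(\xi,\omega)=T(\xi,\Box\omega)
+2\,T(\partial^\alpha\xi,\partial_\alpha\omega).$$
Near $\cC(\cO)$ we have $\Box\omega=d(\partial^\alpha\omega_\alpha)$ and
$\partial_\alpha\omega=d\omega_\alpha$, which are differentials of compactly
supported functions. Both $\xi$ and $\partial^\alpha\xi$ are Killing fields.
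By (v) and (vi), the right side commutes with $\Ain(\cO)$.

Let $\phi$ be a real smooth solution of the Klein--Gordon equation with
compactly supported Cauchy data. Choose it odd in the first transverse
coordinate $y^1$, and with $\partial_{y^1}\partial_u\phi(0)\ne0$. The
corresponding coherent vector $\psi$ belongs to $\cV$, and
$\la\psi,T_{uu}[x]\psi\ra=(\partial_u\phi)^2(x)$. On the hyperplane $y^1=0$,
the function $\partial_u\phi$ vanishes together with its tangential
derivatives. Hence
$$\la\psi,T'_{uu}[u,0,0]\psi\ra
=-2\lambda\,(\partial_{y^1}\partial_u\phi)^2(u,0,0).$$
This is non-positive for all $u$ and negative at $u=0$.
\end{proof}

\section{Concluding remarks}

In three, four and five dimensions, ANEC follows from the general
principles of local quantum field theory once $\Tmn$ is not much more
singular than its canonical dimension indicates. Only the vacuum two-point
function is needed to express this. By Proposition~\ref{counter}, some
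restriction of this kind is necessary. The two-dimensional theorem of
\cite{Ver} is not contained in ours, since it needs neither Lorentz
covariance nor (iv).

The natural complete statement would be that ANEC holds in every
dimension whenever the scaling dimension of $\Tmn$ is below the value
$d+2$ of the counterexample. We have not proved this. Our range is
$\Delta_T\le(d+5)/2$, which excludes the canonical tensor for $d\ge6$.
The limit arises in step 3. The exponent $3/2$ in \eqref{growth} leads to
the space $H^{1/2}$ in Lemma~\ref{vac}(c), and in $H^t$ with $t>1/2$ the
edges of a cut have positive capacity. To go substantially further, one
will probably need information on higher correlation functions of $\Tmn$.

It would also be desirable to extend \eqref{identity} from convex
polyhedral cuts to arbitrary ones. This would let one read the modular
results of \cite{CF,HL,Fau,HLM} as statements about the energy-momentum
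tensor itself for every cut.

\end{document}
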